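\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cir}{\operatorname{circ}}
\newcommand{\lp}{\operatorname{lp}}
\newcommand{\pf}[1]{\par\noindent\textbf{#1}\ }
\newcommand{\done}{\hfill$\square$\par\medskip}
\begin{document}
\title{The longest cycle in a random planar graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P_{n}$ be a uniformly random planar graph on $\{1,\ldots,n\}$,
and let $P_{n,m}$ be the same graph conditioned to have $m$ edges.
Noy conjectured that $P_{n}$ has a cycle of linear length.
We prove this, and show further that the length of the longest cycle, divided by $n$,
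converges in probability to a constant.
The longest path has the same limit,
and both results also hold for $P_{n,\lfloor qn \rfloor}$ for every $q \in (1,3)$.
The main step is to show that any $o(n)$ disjoint paths in a random $3$-connected planar graph
can be joined into one cycle while giving up only $o(n)$ of their edges.
\end{abstract}

\section{Introduction} \label{intro}

The small subgraphs of a random planar graph are well understood.
Write $P_{n}$ for a uniformly random planar graph on $\{1,\ldots,n\}$,
and $P_{n,m}$ for a uniformly random member of the set $\mathcal{P}(n,m)$ of such graphs with $m$ edges.
It was shown in~\cite{msw} that every fixed planar graph occurs in $P_{n}$
asymptotically almost surely (a.a.s.).
Dowden~\cite{dow} described how the fixed subgraphs and components of $P_{n,m}$ change with $\frac{m}{n}$,
and the whole local structure of $P_{n}$ has since been determined by Stufler~\cite{stu}.

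Much less is known about large subgraphs, and the basic example is a long cycle.
Let $\cir(G)$ and $\lp(G)$ denote the lengths of a longest cycle and a longest path in $G$.
In his ICM survey~\cite{noy},
Noy conjectured that there is a constant $c>0$ such that $\cir(P_{n}) \geq cn$ a.a.s.
The best earlier bound that we know of is $\Omega(n^{\log_{3}2})$.
It holds because $P_{n}$ has a $3$-connected component of linear size~\cite{fp,gnr},
to which a theorem of Chen and Yu~\cite{cy} applies.
The exponent $\log_{3}2 \approx 0.63$ is best possible for general $3$-connected planar graphs~\cite{mm}.
Longest cycles in the sparse range $m=\frac{n}{2}+o(n)$ were studied by Kang and Missethan~\cite{km}.

In this paper, we prove the conjecture and strengthen it to a law of large numbers,
valid at every edge density between $1$ and $3$.

\begin{Theorem} \label{main}
For every $q \in (1,3)$ there is a constant $c(q) \in (0,1)$ such that, if $m = qn+O(\sqrt{n})$, then
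\[
\frac{\cir(P_{n,m})}{n} \to c(q) \quad \textrm{and} \quad \frac{\lp(P_{n,m})}{n} \to c(q)
\quad \textrm{in probability.}
\]
The same holds for $P_{n}$ with the constant $c(\kappa)$,
where $\kappa \approx 2.213$ is its limiting edge density.
\end{Theorem}

Local information does not suffice to prove such a result.
It determines how much of a graph can be covered by disjoint paths of large constant length,
but not whether these paths can be combined.
Most of our work goes into showing that they can.
For the rest of the paper, a \emph{random polyhedron} is a uniformly random labelled $3$-connected planar graph
with $v$ vertices and $f$ faces,
where $v \to \infty$ and $\frac{f}{v} \to \theta \in (\frac{1}{2},2)$.
(Euler's formula confines the limit of $\frac{f}{v}$ to $[\frac{1}{2},2]$.)
We write $o_{p}(v)$ for a quantity whose ratio to $v$ tends to $0$ in probability.

\begin{Theorem} \label{join}
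Let $K$ be a random polyhedron,
and let $M$ be the edge set of any collection of $o_{p}(v)$ vertex-disjoint paths in $K$.
Then $K$ has a cycle containing all but $o_{p}(v)$ edges of $M$.
\end{Theorem}

The plan of solving a problem in small regions and then patching the solutions together
goes back to work on the travelling salesman problem~\cite{bhh},
and a limit for the longest cycle in sparse Erd\H{o}s--R\'enyi graphs of large average degree
was obtained in~\cite{af}.
Here we can neither jump between nearby points nor appeal to expansion.
Our patching argument uses planarity instead,
together with an isoperimetric estimate.
The positivity of $c(q)$ comes from Tutte paths,
which were used in a similar way by Jackson and Wormald~\cite{jw}.
We do not compute $c(q)$,
and we do not treat the cases $\frac{m}{n} \to 1$ and $\frac{m}{n} \to 3$.

\medskip

In Section~\ref{cores}, we reduce Theorem~\ref{main} to a statement about polyhedra with random edge lengths.
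In Section~\ref{trees}, we encode a polyhedron by a tree,
and in Section~\ref{bottle} we use the tree to show that bottlenecks are rare.
Theorem~\ref{join} is then proved in Section~\ref{joining},
and Theorem~\ref{main} in Section~\ref{limit}.
The letters $C$ and $c$ stand for positive constants
that depend only on $q$ or $\theta$ and may change from line to line.

\section{Splits, Cores \& Decorations} \label{cores}

In this section, we shall see that $P_{n,m}$ consists of a large polyhedron with small graphs attached.
This picture is known for $P_{n}$ (see~\cite{fp,gnr,stu}),
and a short counting argument gives the version that we need.
We use two enumeration results.

\begin{Proposition}[\cite{gn}, Theorem 3 and its proof] \label{GN}
For each $q \in (1,3)$ there are $x,y>0$ such that the numbers
$g(k,l) = |\mathcal{P}(k,l)| x^{k}y^{l}/k!$ satisfy
\[
\sum_{l} g(k,l) = \Theta(k^{-7/2}), \qquad \max_{l} g(k,l) = O(k^{-4}),
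\]
and $g(n,m) = \Theta(n^{-4})$ whenever $m=qn+O(\sqrt{n})$.
\end{Proposition}

The last two estimates come from the local limit law for the number of edges.
By Theorem~2 of~\cite{gn}, the sequence $(e(P_{n})-\kappa n)/\sqrt{n}$ is tight,
so the part of Theorem~\ref{main} concerning $P_{n}$ follows from the rest by conditioning on $e(P_{n})$.

\begin{Proposition}[\cite{bw}] \label{BW}
The number $R(v,f)$ of rooted $3$-connected planar maps with $v$ vertices and $f$ faces satisfies,
uniformly as $v \to \infty$,
\[
R(v,f) = \Theta \left( \frac{1}{vf} \binom{2v-2}{f+2} \binom{2f-2}{v+2} \right).
\]
\end{Proposition}

For the remainder of the section, let $m=qn+O(\sqrt{n})$.

\begin{Definition}
A \emph{split} of a graph $G$ is a partition $(S,X,U)$ of $V(G)$,
with $|X| \leq 2$ and no edges between $S$ and $U$,
such that each of $G[S \cup X]$ and $G[U \cup X]$ stays planar
when a new vertex is joined to all of $X$.
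\end{Definition}

\begin{Lemma} \label{splits}
For $k \geq 1$, the expected number of splits of $P_{n,m}$ with $k=|S| \leq |U|$ is $O(nk^{-5/2})$.
\end{Lemma}
\pf{Proof}
For $s \leq 2$, consider the graphs with $l$ edges on $k$ labelled vertices and $s$ special ones
that stay planar when a new vertex is joined to the special ones.
Let $a_{s}(k,l)$ be their number multiplied by $x^{k}y^{l}/k!$.
We may give the new vertex the label $k+s+1$
and insert the special vertices into the order of the others in $\binom{k+s}{s}$ ways,
and the resulting graphs are all distinct. Hence
\begin{equation} \label{as}
a_{s}(k,l) \leq C(k+1)\, g(k+s+1,l+s).
\end{equation}
The expectation is at most
$C\sum_{s,l} a_{s}(k,l)\,a_{s}(n-k-s,m-l)/g(n,m)$.
By Proposition~\ref{GN}, the first factor sums to $O(k^{-5/2})$ and the second is $O(n^{-3})$.
\done

\begin{Definition}
A \emph{frame} of a planar graph $G$ is a $3$-connected graph $K$, with $V(K) \subseteq V(G)$, such that
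(a) each component of $G-V(K)$ has at most two neighbours, and
(b) two vertices are adjacent in $K$ exactly when they are adjacent in $G$ or are the neighbours of such a component.

Let $Y$ be the empty set, a vertex of $K$ or an edge of $K$.
The \emph{decoration} at $Y$ consists of the components with neighbourhood $Y$, their edges to $Y$,
and any edge of $G$ within $Y$.
Its \emph{size} is its number of vertices outside $K$.
The \emph{length} of an edge of $K$ is the length of a longest path between its ends in its decoration.
A \emph{core} is a frame whose decorations all have size less than $|V(G)|/10$.
\end{Definition}

The frames are the $3$-connected torsos in Tutte's decomposition~\cite{tut},
so there are at most $|V(G)|$ of them.
A large graph has at most one core,
since two distinct frames have a decoration each that together cover the graph.

\begin{Lemma} \label{core}
$P_{n,m}$ a.a.s.~has a core, with $v$ vertices and $f$ faces, say.
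There are constants $\alpha>0$ and $\theta \in (\frac{1}{2},2)$,
and a distribution $\nu$ on $\{1,2,\ldots\}$ with finite mean, all depending only on $q$,
such that in probability
\begin{itemize}
\item[(i)] $\frac{v}{n} \to \alpha$, $\frac{f}{v} \to \theta$, and the largest decoration has size $o(n)$;
\item[(ii)] the empirical distribution of the edge lengths converges to $\nu$, together with its mean.
\end{itemize}
Given $v$, $f$ and the multiset of lengths,
the core is uniformly distributed and the lengths are assigned to its edges in a uniformly random order.
\end{Lemma}
\pf{Proof}
By Lemma~\ref{splits}, we may assume that $G=P_{n,m}$ has no split with $|S|,|U| \geq \frac{n}{10}$.
Tutte's decomposition has a torso $K$ such that every component of $G-V(K)$ has at most $\frac{n}{2}$ vertices,
and $K$ is $3$-connected, is a cycle, or has at most two vertices.
Group these components by their neighbourhoods.
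Each group has fewer than $\frac{n}{10}$ vertices,
for otherwise some of its components would form one side of a forbidden split.
Thus $K$ has more than two vertices.
If $K$ were a cycle,
the interior of a suitable subpath, with the groups along it, would give a forbidden split.
So $K$ is a core.

Each decoration of positive size is the smaller side of a split, so
\begin{equation} \label{ui}
\EE[\textrm{total size of the decorations of size at least } k] = O(nk^{-1/2}).
\end{equation}
There are at most $4v$ decorations.
It follows that $v \geq \epsilon n$ with probability arbitrarily close to $1$ if $\epsilon$ is small,
and that the largest decoration has size $o_{p}(n)$.

Now give each labelled planar graph with $k$ vertices and $l$ edges the weight $x^{k}y^{l}/k!$,
and weight decorations of size $k$ in the same way.
By~(\ref{as}), the possible decorations of size $k \geq 1$ have total weight $O(k^{-5/2})$.
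So the total weights $Z_{0},Z_{1},Z_{2}$ of the three kinds of decoration are finite,
and the corresponding probability distributions have finite mean size.
Decorations can be chosen freely,
so the pairs (graph, frame with $v$ vertices and $f$ faces) have total weight
\[
W(v,f) = Z_{0}\, \frac{R(v,f)}{4e}\, (xZ_{1})^{v} Z_{2}^{\,e}, \qquad \textrm{where } e=v+f-2.
\]
Moreover, $\sum_{v,f} W(v,f) \leq \sum_{k,l} k\,g(k,l) < \infty$.
By Proposition~\ref{BW}, the non-zero terms are $\exp(v\psi(f/v)+O(\log v))$, where
\[
\psi(s) = 2h(s/2)+2s\,h(1/(2s))+\log(xZ_{1})+(1+s)\log Z_{2}
\]
and $h(t)=-t\log t-(1-t)\log(1-t)$.
Hence $\psi \leq 0$.
The function $\psi$ is strictly concave on $[\frac{1}{2},2]$ and has infinite slope at both ends,
so it has a unique maximiser $\theta$, which is interior.

The pairs with $v \geq \epsilon n$ and $|\frac{f}{v}-\theta|>\epsilon$ therefore have total weight $e^{-\Omega(n)}$.
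Under the weights, the decorations of a given frame are independent.
So, by Chernoff's bound, the same estimate holds for the pairs with $v \geq \epsilon n$
in which the frequency of a given vertex or edge decoration differs from its probability by more than $\epsilon$.
Since $g(n,m)=\Theta(n^{-4})$, these events have probability $o(1)$ for $P_{n,m}$.
By~(\ref{ui}), the mean sizes of the decorations converge along with their frequencies,
and so $\frac{n}{v}$ converges to a finite constant.
The mean length converges too, since a length exceeds the corresponding size by at most $1$.

Finally, the core is unique,
and it remains the core if we replace it by another graph with the same $v$ and $f$ or permute its edge decorations.
This gives the last assertion.
\done

\section{Trees \& Labels} \label{trees}

From now until the proof of Theorem~\ref{main}, $K$ is a random polyhedron,
with one of its two embeddings chosen at random.
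In this section, we shall encode $K$ by a binary tree and collect three estimates for that tree.
The use of labels on a tree to control distances in a map follows~\cite{cs,aa}.

Let $Q$ be the incidence graph between the vertices of $K$ (coloured black) and its faces (coloured white).
This is a simple quadrangulation with $N=v+f$ vertices and $2N-4$ edges,
and the edges of $K$ are the black diagonals of its faces.
Distances and balls $B(u,r)$ will always refer to $Q$.
Choose a uniformly random \emph{root edge} of $Q$.
Deleting it creates a face of length six, which we call the \emph{hexagon}.

A \emph{binary tree} is a plane tree with half-edges, called \emph{stems},
attached so that every node has degree three.
Tour repeatedly around such a tree,
and give \emph{heights} to the corners that are visited,
adding $2$ when passing a stem and subtracting $1$ when moving along an edge.
Each full tour adds $6$.

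\begin{Proposition}[\cite{fps}, Theorem 1.1 and Section 4.1] \label{FPS}
The map $Q$ minus its root edge is the closure of a unique binary tree $T$,
whose nodes are the $N-6$ vertices not on the hexagon.
In the closure, a stem that follows a corner of height $a$
becomes an edge to the first later corner of height $a-1$, and thereby closes a quadrangular face.
The stems for which there is no such corner are joined to the hexagon,
in the unique way that makes the remaining faces inside it quadrangles.
\end{Proposition}

The tree $T$ has $i=v-3$ black nodes and $j=f-3$ white nodes.
We root it at one of its $N-4$ stems, chosen uniformly.
Each node then has a first and a second \emph{slot},
which is either empty (a stem) or filled by a child of the other colour.
By Lagrange inversion, the number of rooted trees with $a$ black nodes, $b$ white nodes and a black root is
\begin{equation} \label{count}
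\frac{1}{2b+1}\binom{2b+1}{a}\binom{2a}{b},
\end{equation}
and symmetrically for a white root.
Let $\PP^{u}$ be the uniform law on all rooted trees with $i$ black and $j$ white nodes.
A rooted tree arises from at most three of the $(N-4)R(v,f)$ equally likely outcomes of our construction,
one for each long diagonal of the hexagon.
Comparing~(\ref{count}) with Proposition~\ref{BW}, we find that
\begin{equation} \label{density}
\textrm{the law of $T$ is at most $C\,\PP^{u}$.}
\end{equation}

Give the root node the \emph{label} $0$,
and give the first and second children of a node $u$ the labels $L(u)-1$ and $L(u)+1$.
Give each vertex of the hexagon the label $\min L$.

\begin{Lemma} \label{labels}
(i) The labels of adjacent vertices of $Q$ differ by at most $11$. \\
(ii) From each node $u$ there is a walk $u=u_{0},u_{1},\ldots$ in $Q$
that finishes by going round the hexagon
and satisfies $L(u_{k}) \leq L(u)-k+C$ for all $k$.
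\end{Lemma}
\pf{Proof}
Passing a slot adds $2$ to the height, whether it is empty or filled.
So if we start at height $-2$ just after the root stem,
then the corners of a node $u$ have heights $L(u)-2$, $L(u)$ and $L(u)+2$ on the first tour.
A stem that ends at a node does so within one further tour.
A stem that ends on the hexagon follows a corner that is no higher than any later corner.
This gives (i).
For (ii), repeatedly follow the edge or stem that comes next in the tour.
Each step leads either to a later corner whose height is smaller by one, or to the hexagon.
\done

We shall compare $\PP^{u}$ with a branching process.
Let $p_{\bullet}=\frac{i}{2j}$ and $p_{\circ}=\frac{j}{2i}$, which are bounded away from $0$ and $1$.
Under the law $\PP^{*}$, the root has a random colour,
and each slot for a black (white) node is filled independently with probability $p_{\bullet}$ ($p_{\circ}$).
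The process is critical, since $4p_{\bullet}p_{\circ}=1$.
Trees with the same numbers of black and white nodes have the same probability up to a constant factor.
If $\pi(a,b)$ is the probability of having $a$ black and $b$ white nodes, then
\begin{equation} \label{pi}
\pi(a,b) \leq C(a+b)^{-2}, \qquad \sum_{a+b=k}\pi(a,b) \leq Ck^{-3/2}, \qquad \pi(i,j) \geq cN^{-2}.
\end{equation}
Indeed, by~(\ref{count}), the contribution of black roots to $\pi(a,b)$ is of order
\[
(a+b)^{-1}\,\PP[\textrm{Bin}(2b+1,p_{\bullet})=a]\;\PP[\textrm{Bin}(2a,p_{\circ})=b].
\]
This vanishes unless $a \leq 2b+1$ and $b \leq 2a$,
and the last factor sums to at most $1$ over $a+b=k$,
because $a+\textrm{Bin}(2a,p_{\circ})$ can be realised as a strictly increasing process in $a$.

Under $\PP^{*}$, each generation has bounded expected size,
and generation $t$ is reached with probability $\Theta(1/t)$
(Kolmogorov's estimate, applied to every second generation).
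Swapping the two slots of a node preserves the law,
so, given the genealogy, the labels along any branch form a simple random walk.
Hence, for $h \geq 2$,
\begin{equation} \label{range}
\PP^{*}[\min L < -h] \geq ch^{-2} \quad \textrm{and} \quad
\PP^{*}[\max |L| \geq h] \leq Ch^{-2}\log h.
\end{equation}
For the first bound, follow one branch to generation $\lceil 4h^{2} \rceil$.
For the second, the probability is at most $C/t+Cte^{-h^{2}/(2t)}$, and we take $t = h^{2}/(8\log h)$.
Both bounds hold for either colour of the root.

\medskip

Our first estimate is a law of large numbers of a standard type (compare~\cite{ald}).
The \emph{fringe} at a node is the subtree formed by the node and all its descendants.

\begin{Lemma} \label{fringe}
For each fixed coloured tree $F$, the proportion of nodes of $T$ with fringe $F$
converges in probability to a constant that depends only on $F$ and $\theta$.
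These constants sum to $1$.
\end{Lemma}
\pf{Proof}
By~(\ref{density}), we may work under $\PP^{u}$.
Suppose that $F$ has $a$ black nodes, $b$ white nodes and, say, a black root.
Distinct copies of $F$ are disjoint,
and removing $s$ of them leaves a tree with $i-sa$ black and $j-sb$ white nodes,
in which $s$ of the $2j-i+O(1)$ empty slots for black nodes are marked.
So, by~(\ref{count}), the $s$th factorial moment of the number of copies is $(1+o(1))(2j\rho)^{s}$ for $s=1,2$, where
\[
\rho = (1-p_{\bullet})
\left(\frac{p_{\bullet}(1-p_{\circ})^{2}}{1-p_{\bullet}}\right)^{a}
\left(\frac{p_{\circ}(1-p_{\bullet})^{2}}{1-p_{\circ}}\right)^{b}.
\]
Chebyshev's inequality gives the convergence.
Now $\rho$ is the probability that a slot for a black node generates $F$ in the branching process.
Since the process dies out, the values $2j\rho$ sum to $2jp_{\bullet}=i$, and similarly for white roots.
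The same is true for the limiting values of $p_{\bullet}$ and $p_{\circ}$, so the constants sum to $1$.
\done

A \emph{pattern} is a finite rooted tree in which some of the unfilled slots are declared to be \emph{holes}.
It \emph{occurs} at a node if the fringe there agrees with it apart from the contents of the holes.
Let $w(F)$ be the probability that the pattern $F$ occurs at the root under $\PP^{*}$,
given that the root has the right colour.

\begin{Lemma} \label{pattern}
If a pattern $F$ has at most $\frac{N}{2}$ nodes and at most $\frac{N}{100}$ holes,
then its expected number of occurrences in $T$ is at most $CNw(F)$.
\end{Lemma}
\pf{Proof}
We count trees with a marked occurrence and, by symmetry, a black root.
Regard $F$ as a single distinguished node whose slots are its holes,
and add one slot to hold the root.
There are now $i'$ black nodes, to be placed in $s_{\bullet}$ slots,
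and $j'$ white nodes, to be placed in $s_{\circ}$ slots, say.
If this is possible at all, then our hypotheses force all four numbers to be $\Theta(N)$.

Number the nodes.
There are $\binom{s_{\bullet}}{i'}\binom{s_{\circ}}{j'}$ ways to choose the filled slots,
and $j'!$ ways to place the white nodes.
Once the white nodes are merged into their parents,
the cycle lemma shows that at most $(i'-1)!$ placements of the black nodes give a tree.
Forgetting the numbering of the undistinguished nodes,
we obtain at most $C\binom{s_{\bullet}}{i'}\binom{s_{\circ}}{j'}$ marked trees.
Their total $\PP^{*}$-probability is thus at most
\[
Cw(F)\,\PP[\textrm{Bin}(s_{\bullet},p_{\bullet})=i']\;\PP[\textrm{Bin}(s_{\circ},p_{\circ})=j'] \leq Cw(F)/N.
\]
We now divide by $\pi(i,j)$ and use~(\ref{density}) and~(\ref{pi}).
\done

The third estimate says that the root is rarely close to the minimum label.
The power of $k$ here is crucial, but a crude dependence on $H$ will do.

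\begin{Lemma} \label{minimum}
For all $H \geq 2$ and $k \geq 1$,
\[
\PP^{*}[\,k \textrm{ nodes},\ \min L \geq -H] \leq e^{C\log^{2}H}k^{-5/2}
\quad \textrm{and} \quad
\PP^{u}[\min L \geq -H] \leq e^{C\log^{2}H}N^{-1}.
\]
\end{Lemma}
\pf{Proof}
Call a tree \emph{steep} if all its nodes other than the root have positive labels.
The first corner of a steep tree is strictly lower than all later corners.
At most six corners in a tour have this property, which does not depend on the rooting.
So, among the rooted trees with $a$ black and $b$ white nodes,
the proportion of steep ones is at most $6/(a+b+2)$.

We shall make a tree with $\min L \geq -H$ steep by planting it in a pattern with one hole.
Call the path from the root of such a pattern to its hole the spine,
and count the hole as filled when computing the probability of the pattern.
Since $4p_{\bullet}p_{\circ}=1$,
a given spine with $t$ steps contributes a factor $\Theta(2^{-t})$.
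So, up to a constant factor, we may treat the labels on the spine as a simple random walk,
with independent branching processes in the side slots.

Let $J$ be a large constant.
We require the first $J$ steps to go up, with empty side slots.
Then, for $h=J,2J,4J,\ldots$, until the label exceeds $H$ at the end of a stage,
we require the spine to travel from $h$ to $2h$ in at most $h^{2}$ steps while staying above $\frac{h}{2}$,
and each side tree on the way to have at most $h^{4}$ nodes and only positive labels.
By~(\ref{pi}) and~(\ref{range}),
stage $h$ has probability at least $c(1-Ch^{-2}\log h)^{h^{2}} \geq h^{-C}$.
These patterns thus have total probability at least $e^{-C\log^{2}H}$.
They have $O(H^{6})$ nodes,
so the same bound holds, with a larger $C$,
for those with some particular numbers $a_{0}$ and $b_{0}$ of black and white nodes.
The hole can be made to suit a given colour by choosing the colour of the root.

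Planting a tree with $k=a+b$ nodes and $\min L \geq -H$ in one of these patterns gives a steep tree.
Each steep tree is built at most $(k+a_{0}+b_{0})/k$ times, since fringes with $k$ nodes are disjoint.
Hence, the trees with $a$ black nodes, $b$ white nodes, a given root colour and $\min L \geq -H$
have total probability at most
$e^{C\log^{2}H}k^{-1}\pi(a+a_{0},b+b_{0})$.
Both claims now follow from~(\ref{pi}).
\done

\section{Balls \& Bottlenecks} \label{bottle}

We now return to the map $Q$.
We shall see (in Lemma~\ref{balls}) that its balls are not too large,
and (in Lemma~\ref{enclosed}) that few vertices lie far behind a small separator.
Much sharper results are known for the uniform infinite planar quadrangulation~\cite{ll},
but we need estimates that hold for every ratio of black to white vertices.

\begin{Lemma} \label{balls}
For all $r \geq 2$, we have $\EE \sum_{u \in V(Q)} \deg(u)\,|B(u,r)| \leq Ne^{C\log^{2}r}$.
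\end{Lemma}
\pf{Proof}
Since the root edge is uniform,
it suffices to bound the expected number of vertices within distance $r$ of it by $e^{C\log^{2}r}$.
By Lemma~\ref{labels}(i), these vertices have labels at most $\min L+11r$.
From a node with such a label,
we reach a stem by passing to the first child at most $11r$ times, and the labels decrease on the way.
If we re-root the tree at this stem, then the description of labels by heights shows that $\min L \geq -Cr$.
The law $\PP^{u}$ is invariant under re-rooting at a uniform stem,
so by Lemma~\ref{minimum} and~(\ref{density}) the expected number of such stems is at most $e^{C\log^{2}r}$.
Each of them accounts for at most $11r+1$ nodes.
\done

\begin{Lemma} \label{sparse}
Let $Y$ be any set of $o_{p}(N)$ vertices of $Q$. Then \\
(i) the degrees of the vertices in $Y$ sum to $o_{p}(N)$; \\
(ii) $Y$ is contained in a connected set of $o_{p}(N)$ vertices of $Q$.
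\end{Lemma}
\pf{Proof}
Lemma~\ref{balls} gives $\EE\sum_{u}\deg(u)^{2}=O(N)$, so (i) follows from the Cauchy--Schwarz inequality.
For (ii), add the hexagon and one adjacent node to $Y$, and then add all ancestors in $T$.
At most $k(|Y|+1)$ of the nodes obtained have a fringe with at most $k$ nodes.
By Lemma~\ref{fringe}, the limiting proportion of nodes with larger fringes tends to $0$ as $k \to \infty$.
\done

\begin{Definition}
A vertex $u$ of $Q$ is \emph{$(\ell,r)$-enclosed} if there is a connected set $X \subseteq V(Q)$,
with $|X| \leq \ell$ and at distance at least $r$ from $u$,
such that the component of $Q-X$ containing $u$ has at most $\frac{N}{2}$ vertices.
\end{Definition}

\begin{Lemma} \label{enclosed}
For all $\ell,r \geq 2$, the expected number of $(\ell,r)$-enclosed vertices is at most $Ne^{C\log^{2}\ell}r^{-1/2}$.
\end{Lemma}
\pf{Sketch of Proof}
The labels behind $X$ cannot be much smaller than those on $X$.
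So an enclosed vertex lies in a large piece of the tree whose labels stay above that of its top node,
and from which very few subtrees descend far.
We compare such pieces with whole trees whose labels hardly drop, which are rare by Lemma~\ref{minimum}.

\medskip
\pf{Full Proof}
The bound is trivial unless $e^{C\log^{2}\ell} \leq \sqrt{r}$ and $r \leq N$.
So we may assume that $r$ and $N$ exceed $\ell^{4}$ by a large constant factor.

Given $Q$ and an enclosed vertex $u$, fix a suitable $X$, and let $A$ be the component of $u$.
The set $A$ spans at most $2|A| \leq N$ edges.
Also, whatever the root edge, the nodes in $A$ induce at most $3\ell+1$ subtrees of $T$,
and so carry at most $|A|+6\ell+2$ stems.
Hence, with probability at least $\frac{1}{9}$,
the root edge does not lie within $A$ and the root of $T$ is not in $A$.
It suffices to count the vertices $u$ for which this happens.
Such a vertex is a node, since a vertex of the hexagon that lies in $A$ is within distance $3$ of $X$.

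Let $h$ be the largest label on $X$.
Since $X$ is connected, all its labels are at least $h-11\ell$.
The walk of Lemma~\ref{labels}(ii) from any node in $A$ must meet $X$.
So, with $H=C\ell$, all nodes in $A$ have labels at least $h-H$,
and $L(u) \geq h-H+r \geq h+\frac{r}{2}$.

Let $E$ be the component of $u$ in the subforest of $T$ formed by the nodes with labels above $h$.
Then $E \subseteq A$ and $|E| \geq \frac{r}{2}$.
Since $E$ does not contain the root, its top node has label $h+1$.
Call the first slots of the nodes of $E$ with label $h+1$ its \emph{exits}, and let $b$ be their number.
We regard $E$ as a pattern whose holes are its exits.
At any given node, exactly one pattern of this form occurs,
namely the one consisting of the descendants that can be reached without going below the label of that node.
At most $\ell$ of the subtrees in the exits meet $X$.
The others lie in $A$, and so have no label below $h-H$.

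Let $B=C\ell^{4}$ for a large constant $C$.
If $b \leq B$, we record the pattern $E$.
If $b>B$, we keep exactly $\ell$ exits as holes, including all those whose subtrees meet $X$,
and record $E$ together with the full contents of the other exits.
Either way, Lemma~\ref{pattern} applies to the recorded pattern.
By~(\ref{range}), the values of $w$ for the patterns that can be recorded for a given $E$ sum to at most
\[
w(E) \ \textrm{ if } b \leq B, \qquad\qquad
w(E)\binom{b}{\ell}(1-cH^{-2})^{b-\ell} \ \textrm{ if } b>B.
\]
In both cases, this is at most $3w(E)e^{-b/B}$.

Now let $H'$ be a large constant multiple of $B$.
Under $\PP^{*}$, the tree in a slot has fewer than $H'$ generations with probability at least $e^{-1/B}$.
So $w(E)e^{-b/B}$ is at most the probability, given the colour of the root,
that $E$ occurs at the root and $\min L \geq -H'$.
Each occurrence of a recorded pattern accounts for at most $|E|$ vertices $u$.
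Thus, by Lemmas~\ref{pattern} and~\ref{minimum}, their expected number is at most
\begin{align*}
CN\sum_{E:\,|E| \geq r/2}|E|\,w(E)e^{-b/B}
& \leq CN\sum_{k \geq r/2}k\,\PP^{*}[\,k \textrm{ nodes},\ \min L \geq -H'] \\
& \leq Ne^{C\log^{2}\ell}r^{-1/2}. \tag*{$\square$}
\end{align*}

We shall use these estimates at a sequence of scales.
Let $r_{t}=\exp(t^{1/3})$, where the integer $t$ is always large enough that $r_{t} \geq 2t^{2} \geq 200$.
Call a vertex $u$ \emph{$t$-bad} if it is $(2t^{2},r_{t})$-enclosed or if $|B(u,3r_{t})| \geq 2^{t/2-1}$,
and let $b_{t}$ be the number of $t$-bad vertices.
By Lemmas~\ref{balls} and~\ref{enclosed},
\begin{equation} \label{bad}
\EE\, b_{t} \leq N\left(e^{C\log^{2}t-t^{1/3}/2}+e^{Ct^{2/3}}2^{-t/2}\right) \leq \frac{CN}{t^{2}}.
\end{equation}
Let us say that $X$ \emph{traps} a set $A$ of vertices
if $A$ meets no component of $Q-X$ that has more than $\frac{N}{2}$ vertices.

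\begin{Lemma} \label{trap}
If a connected set $X$ with $|X| \leq 2t^{2}$ traps a set $A$ with $|A| \geq 2^{t/2}$,
then at least half of the vertices of $A$ are $t$-bad.
\end{Lemma}
\pf{Proof}
The vertices of $A$ at distance at least $r_{t}$ from $X$ are enclosed.
The others are within distance $3r_{t}$ of one another,
and so are all $t$-bad if they make up at least half of $A$.
\done

Trapping sets will come from a standard property of $2$-connected plane graphs.
Suppose that $A$ and $A'$ are two of the components left by deleting a set $S$ of vertices,
and that every vertex of $S$ has neighbours in both.
Then $A$ and $A'$ are separated by a simple closed curve that meets the graph exactly in $S$.
For such a curve in $K$, the vertices and faces that it visits
form a connected set $X$ in $Q$ with $|X| \leq 2|S|$.
No component of $Q-X$ has vertices on both sides of the curve,
so $X$ traps the vertices on one of the two sides.

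\section{Cycles I: Joining Paths} \label{joining}

In this section, we shall prove Theorem~\ref{join}.
A \emph{disc} will mean a closed region of the sphere bounded by a cycle of $K$.
We first turn the paths into the boundaries of a few disjoint discs (Lemma~\ref{close}),
and then merge the discs two at a time (Lemma~\ref{merge}).

\begin{Lemma} \label{close}
Let $M$ be as in Theorem~\ref{join}.
Then there are $o_{p}(N)$ pairwise disjoint discs whose boundaries contain all but $o_{p}(N)$ edges of $M$.
\end{Lemma}
\pf{Sketch of Proof}
Away from a small set, we can colour the faces red and blue so that the colour changes exactly across $M$.
The red regions give discs, but these may touch at vertices,
and pulling a disc back from a vertex may break it into more discs that touch.
We arrange this process so that half of the remaining edges of $M$ are settled in each round.

\medskip
\pf{Full Proof}
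Applying Lemma~\ref{sparse}(i) twice, we see that
\begin{equation} \label{faces}
\textrm{the faces of $K$ incident with any $o_{p}(N)$ vertices have total length $o_{p}(N)$.}
\end{equation}
By Lemma~\ref{sparse}(ii), the ends of the paths lie in a connected set of $o_{p}(N)$ vertices of $Q$.
Replacing its white vertices by the boundaries of the corresponding faces,
we obtain a tree $W$ in $K$, with $o_{p}(N)$ vertices, that contains all the ends.
Draw $K$ in the plane with a face incident with $W$ as the outer face.

By the \emph{outer discs} of a subgraph of $K$,
we shall mean the bounded discs enclosed by the cycles in the boundary of its outer face.
They have disjoint interiors, and their boundaries lie in different blocks of the subgraph.
Call a family of discs \emph{nearly disjoint}
if we can choose a boundary vertex of each disc
so that the discs become pairwise disjoint when each loses its chosen vertex.
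The outer discs of any subgraph are nearly disjoint:
root the block tree of each component,
and choose for each disc the cut-vertex that leads towards the root, if this lies on the disc.

There is a set $J \subseteq E(W)$ such that all degrees in the symmetric difference $M \triangle J$ are even.
Colour the faces of $K$ red and blue so that the colour changes exactly across $M \triangle J$.
Let $H$ be the union of the boundaries of the red faces that are not incident with $W$.
Then $W$ lies in the outer face of $H$, and we claim that so does every blue face.
Indeed, each face of the connected graph $M \cup W$ has a single colour,
and is incident with $W$ because $M$ contains no cycle.
If it is blue then it is disjoint from $H$, and the claim follows.

Consequently, every edge of $M$ that is not on a face incident with $W$
separates the outer face of $H$ from a bounded face,
and so lies on the boundary of an outer disc of $H$.
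Call these edges \emph{live}.
Each outer disc has a boundary edge outside $M$.
Both faces at this edge are red, so the one outside the disc is incident with $W$.
By~(\ref{faces}), we thus have a nearly disjoint family of $o_{p}(N)$ discs,
and all but $o_{p}(N)$ edges of $M$ are live.

To \emph{trim} a disc $D$ at a non-empty set $Y$ of its boundary vertices,
we take the part of $K$ drawn in $D$, delete $Y$, and replace $D$ by the outer discs of what remains.
A boundary edge of $D$ is a boundary edge of one of the new discs,
unless it lies on a face in $D$ that is incident with $Y$.
Each new disc has a boundary edge that was not on the boundary of $D$,
and this edge also lies on such a face.
So, by~(\ref{faces}), if we trim each of $o_{p}(N)$ discs with disjoint interiors at one or two vertices,
then we obtain $o_{p}(N)$ discs and lose $o_{p}(N)$ live edges.

We now describe one round, which starts with a nearly disjoint family.
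First, trim each disc $D$ at its chosen vertex $z$, and discard the new discs that have no live edge.
Discs that come from different $D$ are disjoint.
Those that come from the same $D$ have their boundaries in different blocks,
each containing an edge of the path $\partial D-z$.
So, if we number them in their order along this path,
only consecutive ones can meet, and then in a single vertex.
Set aside either the odd-numbered or the even-numbered ones, whichever have more live edges.
Trim each of the others at one or two vertices,
including those that it shares with the discs set aside.
The discs obtained form a new nearly disjoint family,
and the disc or discs set aside are disjoint from these and from each other.

Each round at least halves the number of live edges that have not been set aside.
After any fixed number $k$ of rounds,
we have therefore set aside $o_{p}(N)$ disjoint discs
whose boundaries contain all but $2^{-k}N+o_{p}(N)$ edges of $M$.
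It remains to let $k$ tend to infinity sufficiently slowly.
\done

Given a family of disjoint vertex sets,
a \emph{link} is a path with its ends in two different sets and no inner vertex in any of them.
We shall use the following consequence of Mader's theorem~\cite{mad}:
if there are at most $k$ vertex-disjoint links, then some set of at most $2k$ vertices meets every link.

\begin{Lemma} \label{merge}
Let $\ell \geq 100$, and suppose that we have $d \geq 2$ disjoint discs,
any two of whose boundaries are joined by $\ell$ vertex-disjoint paths in $K$.
Then some two of them are contained in a disc that is disjoint from the rest
and whose boundary contains all but at most $\frac{5N}{\ell d}$ of their boundary edges.
\end{Lemma}
\pf{Proof}
Let $X$ meet all links between the $d$ boundaries.
Replace the interior of each disc by a new vertex joined to its whole boundary, and delete $X$.
The new vertices now lie in $d$ different components.
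Each of these components has at least $\ell$ neighbours in $X$,
since $\ell$ disjoint links start from each boundary.
Contracting them gives a simple bipartite planar graph,
so $\ell d \leq 2(d+|X|)$.
Hence, there are $k \geq (\ell-2)d/4$ vertex-disjoint links.

Regard the discs and these links as the vertices and edges of a loopless plane multigraph.
By Euler's formula, it has at least $k-d+2$ faces.
At most $2d$ of these have length more than two,
and at most $d$ have a disconnected boundary.
So at least $k-4d \geq \ell d/5$ faces are bounded by two links and by an arc from each of two discs.
Different faces use edge-disjoint arcs,
so for one of them the two arcs have at most $\frac{5N}{\ell d}$ edges in total.
The union of this closed face with its two discs is the required disc.
\done

\pf{Proof of Theorem~\ref{join}}
Fix a large integer $t_{0}$, and start with the discs given by Lemma~\ref{close}.
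There are a.a.s.~at most $2^{-t_{0}}N$ of them.
For $t=t_{0},\ldots,\lfloor \log_{2}N \rfloor$,
we shall reduce the number of discs from at most $\lceil 2^{-t}N \rceil$ to at most $\lceil 2^{-t-1}N \rceil$.

First, discard each disc whose boundary has length less than $2^{t/2}$,
and each disc for which at least half of the boundary vertices are $t$-bad.
This loses at most $2^{1-t/2}N+2b_{t}$ boundary edges.

We claim that any two remaining boundaries are joined by $t^{2}$ disjoint paths.
If not, replace the interior of each of the two discs by a new vertex joined to its boundary.
By Menger's theorem, these two vertices have a minimal separator of size less than $t^{2}$,
which lies on a closed curve as at the end of Section~\ref{bottle}.
The curve can only enter a disc between the two ends of a boundary edge,
and we may push it out across that edge.
We thus obtain a connected set of at most $2t^{2}$ vertices of $Q$ that traps one of the two boundaries,
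contradicting Lemma~\ref{trap}.

Now apply Lemma~\ref{merge} repeatedly, with $\ell=t^{2}$,
until at most $\lceil 2^{-t-1}N \rceil$ discs remain.
Its hypothesis persists, because the discs only grow,
and so the disjoint paths can simply be shortened.
The number of discs falls by a factor of at most two,
so these merges lose at most $5N/t^{2}$ boundary edges.

After the last stage, there is at most one disc.
By~(\ref{bad}), the total number of edges lost in all stages is at most
$\sum_{t \geq t_{0}}(2^{1-t/2}N+2b_{t}+5N/t^{2})$, which has expectation at most $CN/t_{0}$.
Since $t_{0}$ was arbitrary, Markov's inequality completes the proof.
\done

\section{Cycles II: The Limit} \label{limit}

Theorem~\ref{join} allows us to replace the longest cycle by a quantity that can be computed locally.
Before doing this, we need to know that the limit will not be zero.
We use a theorem of Thomassen~\cite{tho}, which extends one of Tutte:
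any two vertices of a $2$-connected planar graph $G$ are joined by a path $P$
such that every component of $G-V(P)$ has at most three neighbours.

\begin{Lemma} \label{positive}
There is a constant $c>0$ such that $\PP[\lp(K) \geq cv] \geq \frac{1}{2}$ for all large $v$.
\end{Lemma}
\pf{Proof}
By~(\ref{bad}), we may fix $t$ so that $b_{t} \leq \frac{v}{4}$ with probability at least $\frac{1}{2}$.
Suppose that this holds.
For large $v$, we can then choose vertices $u,u'$ of $K$ that are not $t$-bad
and are at distance more than $3r_{t}$ in $Q$.
Let $P$ be a path between them as in Thomassen's theorem.

Each component $A$ of $K-V(P)$ has a set $S$ of exactly three neighbours.
Since $K$ is $3$-connected and has no $K_{3,3}$ minor,
$K-S$ has just one other component $A'$, and $u,u' \in A' \cup S$.
Some connected set $X \supseteq S$ of at most six vertices of $Q$ traps $A$ or $A'$.
It cannot trap $A'$, for then $u$ and $u'$, not being enclosed, would both be within distance $r_{t}$ of $X$.
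So, by Lemma~\ref{trap}, the components $A$ with at least $2^{t/2}$ vertices have total order at most $2b_{t}$.
By planarity, there are at most $2|V(P)|$ components altogether.
Hence, $v \leq (1+2^{1+t/2})|V(P)|+\frac{v}{2}$.
\done

\begin{Theorem} \label{weighted}
Let $K$ be a random polyhedron,
and give its edges independent lengths with a distribution $\nu$ on $\{1,2,\ldots\}$ that has finite mean.
Then the largest total length of a cycle and the largest total length of a path, divided by $v$,
both converge in probability to the same constant $\gamma(\theta,\nu)>0$.
\end{Theorem}
\pf{Proof}
Since $\nu$ has finite mean, for each $\epsilon>0$ there is a $\delta>0$ such that a.a.s.
\begin{equation} \label{light}
\textrm{every set of at most $\delta v$ edges has total length at most $\epsilon v$.}
\end{equation}
For $\lambda \geq 1$ and a graph $G$ with edge lengths,
let $\Phi_{\lambda}(G)$ be the maximum, over all collections of vertex-disjoint paths in $G$,
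of their total length minus $\lambda$ times their number.
Then $\Phi_{\lambda}$ is non-negative and additive over components,
and deleting an edge changes it by at most $\lambda$ plus the length of that edge.
We first show that $\Phi_{\lambda}(K)/v$ converges in probability to a constant $\gamma_{\lambda}$.

Let $\beta_{k}$ be the limiting proportion of nodes of $T$ whose fringes have more than $k$ nodes,
so that $\beta_{k} \to 0$ by Lemma~\ref{fringe}.
Let $\mathcal{F}_{k}$ be the family of maximal fringes with at most $k$ nodes.
For $F \in \mathcal{F}_{k}$, consider the stems of $F$ that end before the tour leaves $F$.
The black diagonals of the faces that they close form a subgraph $K(F)$ of $K$,
which is determined by the coloured tree $F$.
These subgraphs are vertex-disjoint.
The number of members of $\mathcal{F}_{k}$ of any given shape is a fixed linear combination of fringe counts.
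So, by Lemma~\ref{fringe} and the weak law of large numbers,
$\frac{1}{v}\sum_{F \in \mathcal{F}_{k}}\Phi_{\lambda}(K(F))$ converges in probability to a constant.

We must check that few edges of $K$ lie outside the graphs $K(F)$.
The number of edges of $K$ exceeds the number of stems by two,
and at most $3\beta_{k}N+o_{p}(N)$ stems lie outside the members of $\mathcal{F}_{k}$.
Now consider the stems of $F$ that end after the tour leaves $F$.
Apart from those that end on the hexagon, any two that start at the same height end at the same corner.
So they have $O(1+\mathrm{depth}(F))$ different ends.
Since $|\mathcal{F}_{k}| \leq 2\beta_{k}N+o_{p}(N)$, for every fixed $k'$ we have
\[
\sum_{F \in \mathcal{F}_{k}}(1+\mathrm{depth}(F)) \leq (2k'\beta_{k}+\beta_{k'})N+o_{p}(N).
\]
The coefficient of $N$ can be made arbitrarily small by choosing $k'$ and then $k$ large.
As $\EE\sum_{u}\deg(u)^{2}=O(N)$,
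the Cauchy--Schwarz inequality shows that the proportion of omitted edges is then small with probability close to $1$.
By~(\ref{light}), $\Phi_{\lambda}(K)/v$ can thus be approximated arbitrarily well in probability
by sequences that converge to constants, and so it converges to a constant $\gamma_{\lambda}$.

As $\lambda \to \infty$, the constants $\gamma_{\lambda}$ decrease to a limit $\gamma$.
Every path has total length at most $\Phi_{\lambda}(K)+\lambda$.
So $\gamma>0$ by Lemma~\ref{positive},
and all paths have total length at most $\gamma v+o_{p}(v)$.
By~(\ref{light}), the same bound holds for cycles.

Conversely, let $\lambda=\lambda(v)$ tend to infinity so slowly that $\Phi_{\lambda}(K)/v \to \gamma$ in probability.
An optimal collection has total length at least $\gamma v-o_{p}(v)$.
The number of its paths is at most $\frac{1}{\lambda}$ times the total length of $K$, which is $o_{p}(v)$.
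By Theorem~\ref{join} and~(\ref{light}),
$K$ has a cycle, and hence also a path, of total length at least $\gamma v-o_{p}(v)$.
\done

In particular, taking all lengths equal to $1$
gives a law of large numbers for the longest cycle in a random polyhedron.
The general case gives our main result.

\medskip
\pf{Proof of Theorem~\ref{main}}
Let $K$ be the core of $P_{n,m}$, and let $\alpha$, $\theta$ and $\nu$ be as in Lemma~\ref{core}.
Every cycle in $K$ expands to a cycle in $P_{n,m}$ of the same total length.
Conversely, the core vertices on a path in $P_{n,m}$ form a path in $K$.
The part between two consecutive core vertices lies in the decoration of the edge joining them,
and each of the at most two remaining parts lies in a single decoration.
So $\lp(P_{n,m})$ exceeds the largest total length of a path in $K$ by at most $o_{p}(n)$.

Now take one independent sample from $\nu$ for each edge of $K$,
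and match these samples with the actual lengths in increasing order, breaking ties at random.
By Lemma~\ref{core}, this assigns independent lengths to the edges,
and the differences between the two assignments sum to $o_{p}(n)$ in absolute value.
Conditioning on $v$ and $f$, we may therefore apply Theorem~\ref{weighted}.
Since $\cir(G) \leq \lp(G)+1$, both limits exist and equal $c(q)=\alpha\gamma(\theta,\nu)>0$.
Finally, $c(q)<1$, because $P_{n,m}$ a.a.s.~has linearly many pendant edges~\cite[Lemma~4]{dow}.
\done

\end{document}
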